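# Almost global existence for typical small periodic gravity water waves in deep water

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two-dimensional, irrotational, space-periodic gravity water waves in infinite depth, without surface tension. For every $r$, we prove that sufficiently smooth random data of size $\varepsilon$ produce, with probability tending to one, solutions that exist and stay small for times $\varepsilon^{-r}$. The best previous lifespan for such data was $\varepsilon^{-3}$. The equation is quasilinear and resonant, and it has no external parameter.

## 1. Introduction

On $\mathbb T=\mathbb R/2\pi\mathbb Z$, the equations for $u=(\eta,\psi)$ are

$$
\eta_t=G(\eta)\psi,\qquad 
\psi_t=-\eta-\frac12\psi_x^2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}, \tag{1}
$$

where $G(\eta)$ is the Dirichlet–Neumann operator of $\{y<\eta(x)\}$. We take $\eta$ of mean zero and $\psi$ modulo constants, also represented with mean zero. Set

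$$
z=\frac{|D|^{-1/4}\eta+i|D|^{1/4}\psi}{\sqrt2}=\frac1{\sqrt{2\pi}}\sum_{k\ne0}z_ke^{ikx}.
$$

Then (1) reads $\dot z_k=-i\partial_{\bar z_k}H$, with $H=\frac12\int(\psi G(\eta)\psi+\eta^2)$. The linear frequencies are $\omega_k=|k|^{1/2}$.

### Previous results

For data of size $\varepsilon$, the energy estimates of [W1, IP, AD, HIT] give the lifespan $\varepsilon^{-2}$. Berti, Feola and Pusateri [BFP] reached $\varepsilon^{-3}$; see also Wu [W2], Zheng [Z], Deng–Ionescu–Pusateri [DIP1] and the survey [B]. To my knowledge this is the best known bound on a fixed torus, even for random data. Because of five-wave resonances, [BFP] expects it to be optimal as a stability time for *all* data.

Feola and Giuliani [FG] constructed global quasi-periodic solutions, for special data lying on finite-dimensional tori. The random-data result [DIP2] reaches $\varepsilon^{-8/3+}$ in a different regime, with a large torus and large total energy.

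Lifespans $\varepsilon^{-r}$ for every $r$ are known in two other settings.

* **Quasilinear equations with a generic external parameter.** Examples are surface tension (Berti–Delort [BD], Berti–Maspero–Murgante [BMM]) and a convolution potential (Feola–Iandoli [FI]).
* **Typical data, when the nonlinearity has lower order than the dispersion.** See Bourgain [Bo], Bernier–Faou–Grébert [BFG] and Bernier–Grébert [BG].

Neither covers (1). Gravity and the period scale out, and the nonlinearity has order $1$ while the dispersion has order $1/2$.

### The result

Call a nonincreasing function $w:\{1,2,\dots\}\to(0,\infty)$ an *$s$-weight* if, for some $C$,

$$w(k)\le Ck^{-s},\qquad w(k)\le Ck^2w(2k).$$

Examples are $k^{-s'}$ with $s'\ge s$, and $e^{-(\log k)^2}$. Let $g_k$, $k\neq0$, be independent standard complex Gaussians, and define $u_0$ by

$$z_k(0)=\varepsilon\,w(|k|)\,g_k. \tag{2}$$

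**Theorem.** *For all $r\ge1$ and $\sigma\ge0$ there are $s_0,\delta>0$ with the following property. Let $w$ be an $s_0$-weight and let $0<\varepsilon<\varepsilon_0(r,\sigma,w)$. Then, with probability at least $1-\varepsilon^\delta$:*

1. *The classical solution of (1), (2) exists for $|t|\le\varepsilon^{-r}$ and is continuous in $H^{\sigma+1}$.*
2. *On this interval, $\displaystyle\sum_k|k|^{2\sigma}\big||z_k(t)|^2-|z_k(0)|^2\big|\le\varepsilon^{12/5}$.*
3. *On this interval, $u(t)$ stays within $\varepsilon^r$ in $H^\sigma$ of a quasi-periodic function of $t$ with at most $\varepsilon^{-\delta}$ frequencies.*

The weight $e^{-(\log k)^2}$ works for all $r$ at once. The Borel–Cantelli lemma therefore gives the following.

**Corollary.** *Let $w(k)=e^{-(\log k)^2}$ and let $T_\varepsilon$ be the lifespan. Almost surely, $\log T_\varepsilon/\log(1/\varepsilon)\to\infty$ along $\varepsilon=2^{-n}$.*

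The theorem requires $s_0$ much larger than $\sigma$. It makes no claim about the exceptional data or about global existence.

### Method

The starting point is the idea of [FI], which follows [BD]. One first diagonalizes the system up to arbitrarily smoothing remainders and makes its top-order coefficient constant by a diffeomorphism. The smoothing then pays for the derivatives lost to small divisors.

Here the smoothing (Lemma 6) reduces the stability problem to $N=\varepsilon^{-\delta}$ modes, where every fixed power of $N$ is harmless. For these modes the amplitudes serve as parameters, as in [Bo, BFG, BG]. We bring the modes in scale by scale, in the spirit of [P].

As in [BBHM, BFP, FG], straightening the transport term is itself a small divisor problem. One triangular identity, (7) below, controls both families of divisors.

## 2. Known facts and conventions

Write $\|\cdot\|_\nu$ for the $H^\nu$ norm, $\Pi_M$ for the projection on $|k|\le M$, and $\mathcal H=-i\operatorname{sign}D$. Write (1), with means removed, as $u_t=F(u)$. Put

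$$B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-\eta_xB.$$

Besides standard pseudodifferential calculus, we use five known facts.

**(F1)** [BMV, Theorem 1.2]. For $\nu=\frac72,\frac92,\dots$, the map $\eta\mapsto G(\eta)\in\mathcal L(H^\nu,H^{\nu-1})$ is analytic on $\{\eta\in H^\nu:\|\eta\|_{7/2}<c_\nu\}$. In particular $F,V,B$ are bounded holomorphic maps from a small complex ball of $H^\nu$ to $H^{\nu-1}$.

**(F2)** [BM, Proposition 2.37; FG, Proposition B.1]. For each $\rho$ there is $\nu$ such that $G(\eta)-|D|:H^{-\rho}\to H^\rho$ is uniformly bounded for $\|\eta\|_\nu$ small.

**(F3)** [L]. The shape derivative is $d_\eta(G(\eta)\psi)[\alpha]=-G(\eta)(B\alpha)-(V\alpha)_x$.

Hence the differential of the right side of (1) is

$$
L(u)\binom{\alpha}{\phi}=\binom{G(\eta)(\phi-B\alpha)-(V\alpha)_x}{-\alpha-V\phi_x+BG(\eta)(\phi-B\alpha)-BV_x\alpha}. \tag{3}
$$

Along any path $u(t)$, if $\partial_t(\alpha,\phi)=L(u)(\alpha,\phi)+(f_1,f_2)$, then the good unknown $\beta=\phi-B\alpha$ satisfies

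$$
\alpha_t+(V\alpha)_x-G(\eta)\beta=f_1,\qquad \beta_t+V\beta_x+a\alpha=f_2-Bf_1, \tag{4}
$$

where $a=1+B_t+VB_x$.

**(F4)** [ABZ, dP], as stated in [BFP, Theorem 1.3]. Let $X^\nu=(H^{\nu+1/2})^2\times(H^\nu)^2$ with $\nu>3/2$. Data with $(\eta,\psi,V,B)\in X^\nu$ have a unique local solution, continuous in $X^\nu$. It continues in $X^\nu$ as long as its $X^5$ norm stays bounded.

**(F5)** [DZ, CW]; see [BFP, Theorems 1.1 and 1.4]. Remove the cubic terms of $H$ by the formal Birkhoff transformation. The resonant part of the resulting quartic term depends only on the actions $I_k=|z_k|^2$, and equals

$$
Z_4(I)=\frac1{2\pi}\sum_{j,k}jk\min(|j|,|k|)I_jI_k-\frac1{4\pi}\sum_k|k|^3I_k^2 .
$$

**Parameters.** We may assume that $r\ge5$ is an integer. Fix an integer $m\ge\max(\sigma+2,m_0)$, where $m_0\ge 20$ is a large absolute constant. Set

$$
T=\varepsilon^{-r},\quad \kappa=\tfrac1{100},\quad n_*=300r,\quad d=200n_*,\quad R=100mr,
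$$
$$
N=\lceil\varepsilon^{-\delta}\rceil,\qquad N_0=\lceil\varepsilon^{-\delta_0}\rceil .
$$

The remaining constants are chosen in this order:

1. $\delta$ small, depending on $r,m$;
2. $\rho$ with $\delta(\rho-1)\ge r+1$;
3. an integer $\nu_1$ large, depending on $\rho,m$;
4. $\delta_0\le\delta/2$ small;
5. $s_0$ large.

Finally $\varepsilon$ is small. Constants in $\lesssim$ may depend on all these choices and on $w$, but not on $\varepsilon$ or the data. The symbol $O(\varepsilon^\infty)$ means $\lesssim\varepsilon^M$ for every $M$.

We write $X\preccurlyeq Y$ if $X\lesssim N^CY$ **with an exponent $C$ depending only on $r$ and $m$**. Only finitely many such exponents occur. We take $\delta$ so small that every factor hidden in $\preccurlyeq$ is at most $\varepsilon^{-\kappa/(2n_*)}$.

## 3. A finite-dimensional system

Let $E$ be the space of states with frequencies $1\le|k|\le N$. On its complexification, $z_k$ and $\bar z_k$ are independent coordinates, $I_k=z_k\bar z_k$, and $|\cdot|$ is the sup norm. Points of $E$ are called *real*. A function or map is real if it takes real values at real points.

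Let $F_K$ and $\varphi_K^t$ be the vector field and flow of a Hamiltonian $K$, and let $\{f,K\}$ be the derivative of $f$ along $F_K$. Translations act by $\tau_y(z_k,\bar z_k)=(e^{iky}z_k,e^{-iky}\bar z_k)$. Put $\partial f=\frac d{dy}f\circ\tau_y|_{y=0}$.

For $\ell\in\mathbb Z^{2N}$, let $f_\ell$ be the Fourier component of $f$ that is multiplied by $e^{i\ell\cdot\vartheta}$ under the rotations $(z_k,\bar z_k)\mapsto(e^{i\vartheta_k}z_k,e^{-i\vartheta_k}\bar z_k)$. With $|\ell|=\sum|\ell_k|$ and $p(\ell)=\sum k\ell_k$, we have

$$\partial f_\ell=ip(\ell)f_\ell,\qquad \{f_\ell,Z(I)\}=-i(\ell\cdot\nabla Z)f_\ell .$$

Since $\sqrt j+\sqrt k-\sqrt{j+k}\ge2-\sqrt2$ for $j,k\ge1$,

$$
|\omega\cdot\ell|\ge\tfrac12\quad\text{if } |\ell|=1,\ \text{ or if }\ 0<|\ell|\le3\text{ and }p(\ell)=0. \tag{5}
$$

For $|\ell|\le4$, the number $\omega\cdot\ell$ is an algebraic integer of degree at most $16$, with conjugates bounded by $4\sqrt N$. So it either vanishes or has modulus at least $(4\sqrt N)^{-15}$.

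Write $H=H_2+H_3+\cdots$, and let $\chi_3$ solve $\{H_2,\chi_3\}=-H_3$. The quartic term in (F5) is $H_4+\frac12\{H_3,\chi_3\}$. Let $Q$ be the part of $\frac12\{H_3,\chi_3\}|_E$ in which the summation index of the bracket has $|k|>N$. Define

$$H^\sharp=H|_E+Q.$$

By construction, the quartic Birkhoff normal form of $H^\sharp$ is exactly $Z_4|_E$. The coefficients of $Q$ are $\preccurlyeq1$. By conservation of momentum, **each monomial of $Q$ has at least two factors with index $|k|>N/2$**.

### Frames

A *frame* is a quadruple $(\Phi,\Gamma,K,S)$ of real holomorphic maps on a translation-invariant open set, with $\Gamma,K,S$ scalar, such that:

* $\Phi$ is symplectic, commutes with translations, and $K=H^\sharp\circ\Phi$;
* for every real trajectory $\zeta(t)$ of $K$, the function $X(t,y)=y+\Gamma(\tau_y\zeta(t))$ satisfies

$$
\partial_tX+S(\tau_y\zeta(t))\,\partial_yX=V\big(\Phi(\zeta(t))\big)(X). \tag{6}
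$$

Thus $S$ is the transport speed in the coordinate $y$. The trivial frame is $(\mathrm{id},0,H^\sharp,V(\cdot)(0))$. By the chain rule, two operations produce new frames.

**(I)** Compose all four entries on the right with a real symplectic map that commutes with translations.

**(II)** For a small real function $\gamma$, write $(f\circ\tau_\gamma)(\zeta)=f(\tau_{\gamma(\zeta)}\zeta)$, and replace $\Gamma,S$ by

$$
\gamma+\Gamma\circ\tau_\gamma,\qquad \frac{S\circ\tau_\gamma-\{\gamma,K\}}{1+\partial\gamma}.
$$

**Lemma 1.** *On a polydisc $|z|<N^{-C}$ there is a frame with*

$$K=\omega\cdot I+Z_4(I)+P,\qquad S=c_2(I)+q,\qquad c_2(I)=\frac1\pi\sum_kk|k|I_k,$$

*where $|P|\preccurlyeq|z|^5$, $|q|\preccurlyeq|z|^3$ and $|\Gamma|\preccurlyeq|z|$. Moreover $\Phi=\Phi_0:=\varphi^1_{\chi_3}\circ\varphi^1_{\chi_4}$, where $\chi_j$ is a real translation-invariant homogeneous polynomial of degree $j$ with coefficients $\preccurlyeq1$.*

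*Proof.* Apply (II) to the trivial frame with $\gamma=-(\mathcal H\eta)(0)$. Up to cubic terms, $V=\psi_x-\eta_x|D|\psi$ and $\eta_t=|D|\psi+\Pi_NG_1(\eta)\psi$, with $G_1$ linear in $\eta$.

The linear part of the new speed is $\psi_x+\mathcal H|D|\psi=0$. Its quadratic part is the value at $x=0$ of

$$-\eta_x|D|\psi-(\mathcal H\eta)\psi_{xx}+\mathcal H\Pi_NG_1(\eta)\psi .$$

This is a linear combination of the products $\hat\eta_j\hat\psi_k$, where

$$\hat\eta_k=\frac{|k|^{1/4}(z_k+\bar z_{-k})}{\sqrt2},\qquad \hat\psi_k=\frac{|k|^{-1/4}(z_k-\bar z_{-k})}{i\sqrt2}.$$

The terms with $j=-k$ add up to the spatial mean, which is $\frac1\pi\int\psi_x|D|\eta=c_2(I)$. All other monomials have $\omega\cdot\ell\ne0$. This is clear if $|j|\ne|k|$. For $j=k$ it follows from $\hat\eta_k\hat\psi_k=(z_k^2-\bar z_{-k}^2)/2i$.

Next apply (I) with the two usual Birkhoff transformations. This gives the stated $K$ and leaves the quadratic part of the speed unchanged. Finally apply (II) with the quadratic $\gamma$ for which $\{\gamma,H_2\}$ is the nonresonant quadratic part of the speed. The bounds follow from (F1), the divisor bounds above and Cauchy's inequalities. ∎

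The formulas for $Z_4$ and $c_2$ give the key identity

$$
\partial_{I_k}Z_4-k\,c_2(I)=-\frac{|k|^3}{2\pi}I_k-\frac k\pi\sum_{|j|>|k|}j(|j|-|k|)I_j. \tag{7}
$$

For $\ell\ne0$, let $j(\ell)=j(-\ell)$ be an index of smallest modulus in the support of $\ell$. By (7), with $j=j(\ell)$,

$$
\big|\partial_{I_j}\big(\ell\cdot\nabla Z_4-p(\ell)c_2\big)\big|=\frac{|\ell_j||j|^3}{2\pi}\ge\frac1{2\pi}. \tag{8}
$$

## 4. A multiscale normal form

### 4.1 Domains

For $\xi\in[0,\infty)^{2N}$, $h>0$ and $\varrho\ge2$, put $b_k=\varrho\sqrt{\xi_k+h}$. Define $\mathcal D=\mathcal D(\xi,h,\varrho)$ and its dilates by

$$\lambda\mathcal D=\{|I_k-\xi_k|<\lambda h,\ \ |z_k|,|\bar z_k|<\lambda b_k\ \text{ for all }k\}.$$

**Lemma 2.** *Fix $0<\lambda'<\lambda$. Let $f,\chi,\gamma$ be bounded holomorphic functions on $\lambda\mathcal D$, with sup norm $\|\cdot\|$.*

*(a) Let $\lambda=1$. At a point of $\mathcal D$ where $|z_k|,|\bar z_k|\le t_kb_k$ with $t_k\le1$, we have $|f_\ell|\le\|f\|\prod t_k^{|\ell_k|}$. Also, $f_0$ is a holomorphic function of $I$ on $|I-\xi|<h$.*

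*(b) On $\lambda'\mathcal D$,*

$$\frac{|\{I_k,\chi\}|}h+\frac{|\{z_k,\chi\}|+|\{\bar z_k,\chi\}|}{b_k}\lesssim\frac{\|\chi\|}h,\qquad |\{f,\chi\}|\lesssim\frac{\|f\|\|\chi\|}h .$$

*If $\|\chi\|\ll h$ and $|t|\le1$, then $\varphi_\chi^t(\lambda'\mathcal D)\subset\lambda\mathcal D$ and $|f\circ\varphi^t_\chi-f|\lesssim\|f\|\|\chi\|/h$.*

*(c) On $\lambda'\mathcal D$, $|\partial f|\lesssim N\|f\|$. If $N\|\gamma\|\ll1$, then $|f\circ\tau_\gamma-f|\lesssim N\|\gamma\|\|f\|$.*

*Proof.* (a) The map $(z_k,\bar z_k)\mapsto(\theta z_k,\theta^{-1}\bar z_k)$ preserves $I$ and multiplies $f_\ell$ by $\theta^{\ell_k}$. Let $\theta\to t_k^{-1}$ if $\ell_k>0$, and $\theta\to t_k$ if $\ell_k<0$. The point stays in $\mathcal D$, where $|f_\ell|\le\|f\|$. The same invariance gives $f_0=f_0(\sqrt I,\sqrt I)$. This is even in each square root, hence holomorphic in $I$.

(b) From a point of $\lambda'\mathcal D$, one can rotate by a complex angle of fixed small size without leaving $\lambda\mathcal D$. One can also move a single coordinate $z_k$ or $\bar z_k$ by $ch/b_k$. Cauchy's inequality gives the first estimate. Used on an intermediate dilate, it shows that the flow stays in $\lambda\mathcal D$ for complex times $|t|\le ch/\|\chi\|$. Cauchy's inequality in $t$ gives the rest.

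(c) Complex translations with $|y|\le c/N$ map $\lambda'\mathcal D$ into $\lambda\mathcal D$. Apply Cauchy's inequality in $y$. ∎

### 4.2 Boxes

Fix numbers $A_k=\varepsilon^2w(|k|)^2Y_k$ with $N^{-2}\le Y_k\le N$, for $1\le|k|\le N$. Monotonicity and the doubling condition on $w$ give

$$A_{k'}\preccurlyeq A_k\qquad\text{whenever }|k'|\ge|k|/d. \tag{9}$$

For $0\le n\le n_*$, set

$$h_n=\varepsilon^{2+(n-1)\kappa},\qquad \varrho_n=\varepsilon^{-\kappa(2-n/n_*)}.$$

Bisect $[0,A_k]$ repeatedly, stopping as soon as the pieces have length $s_{n,k}\le h_n/4$. Then $s_{n,k}\ge\min(A_k,h_n/8)$. Products of these pieces are the *boxes of level $n$*. They are nested, and the only box of level $0$ is $\mathfrak B_0=\prod[0,A_k]$.

For a box $\mathfrak B$ of level $n$ with lower corner $\xi$, put

$$\mathcal D(\mathfrak B)=\mathcal D(\xi,h_n,\varrho_n),\qquad \widehat{\mathfrak B}=\{z\in E:I(z)\in\mathfrak B\}.$$

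Lebesgue measure on $E$ projects to a constant multiple of Lebesgue measure in the actions.

A frame on $\mathcal D(\mathfrak B)$ is *normalized* if

$$K=\text{const}+Z(I)+P,\quad Z=\varpi\cdot I+Z_4,\qquad S=c(I)+q,\quad c=c_0+c_2,$$

where $\varpi,c_0$ are real constants and

$$
\begin{gathered}
\|P\|\preccurlyeq\varepsilon^{1/2}h_n^2,\qquad \|q\|\preccurlyeq\varepsilon^{1/4}h_n,\qquad |\varpi-\omega|+|c_0|\preccurlyeq h_0,\\
\|\Gamma\|\preccurlyeq\varepsilon^{1/5},\qquad \|\Phi\|\le\varepsilon^{9/10},\qquad \|I\circ\Phi-I\|\preccurlyeq\varepsilon^{2.44}.
\end{gathered}\tag{10}
$$

The exponents hidden in (10) may grow with $n$. This is harmless, since $n\le n_*$. On $\mathcal D(\mathfrak B_0)$ we have $|z|<\varepsilon^{1-5\kappa/2}$, so the frame of Lemma 1 is normalized.

**Lemma 3.** *Let $\mathfrak B$ have level $n<n_*$ and carry a normalized frame. Apart from sub-boxes of total relative volume at most $N^{-2}$, every sub-box $\mathfrak B'$ of level $n+1$ carries a normalized frame with $\Phi'=\Phi\circ\varphi^1_\chi$. Here $\chi$ is real and translation invariant, has only harmonics $|\ell|\le d$, and satisfies $|\chi|\preccurlyeq\varepsilon^{1/2-2\kappa}h_{n+1}$ on $10\mathcal D(\mathfrak B')$.*

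*Proof.* Write $h=h_n$, $h'=\varepsilon^\kappa h$ and $\mathcal D'=\mathcal D(\mathfrak B')$, and let $\xi'$ be the lower corner of $\mathfrak B'$. In this proof $O(Y)$ denotes a term that is $\preccurlyeq Y$. Since $|\xi'-\xi|\le h/4$, we have $10\mathcal D'\subset\frac12\mathcal D(\mathfrak B)$.

*Step 1: divisors.* Define the affine functions

$$\Delta_\ell(I)=\ell\cdot\nabla Z(I)-p(\ell)c(I).$$

They satisfy $\sum_j|\partial_{I_j}\Delta_\ell|\lesssim N^4$ for $|\ell|\le d$. Call $\ell$ *active* if $0<|\ell|\le d$ and $A_{j(\ell)}\ge N^{d+8}h'$. Discard $\mathfrak B'$ if $|\Delta_\ell(\xi')|<N^5h'$ for some active $\ell$.

A box discarded because of $\ell$ lies in $\{|\Delta_\ell|\le2N^5h'\}$. By (8), this set has relative volume in $\mathfrak B$ at most

$$CN^5h'/s_{n,j(\ell)}\lesssim N^5\max(N^{-d-8},\varepsilon^\kappa)\lesssim N^{-d-3}.$$

There are $\lesssim N^d$ choices of $\ell$, so the discarded fraction is at most $N^{-2}$.

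Fix a retained box. Let $\mathscr L$ consist of the active $\ell$, together with those $|\ell|\le d$ for which $|\omega\cdot\ell|\ge\frac12$. Then $|\Delta_\ell|\ge h'$ on $10\mathcal D'$ for every $\ell\in\mathscr L$. For the second kind, this holds because $\Delta_\ell=\omega\cdot\ell+O(h_0)$.

*Step 2: the other harmonics shrink with the domain.* Apply Lemma 2(a) on $\mathcal D(\mathfrak B)$, at points of $10\mathcal D'$. We may take

$$t_k=10\,\varepsilon^{\kappa/n_*}\Big(\frac{\xi'_k+h'}{\xi_k+h}\Big)^{1/2}\le10\,\varepsilon^{\kappa/n_*}.$$

The harmonics of $f$ with $|\ell|>d$ contribute at most $\|f\|\sum_{j>d}(40N\varepsilon^{\kappa/n_*})^j\le2\varepsilon\|f\|$.

Now let $0<|\ell|\le d$ and $\ell\notin\mathscr L$. By (9), $\xi'_k\le A_k\preccurlyeq h'$ on the support of $\ell$. Hence $|f_\ell|\preccurlyeq(h'/h)^{|\ell|/2}\|f\|$. By (5), $|\ell|\ge2$, and $|\ell|\ge4$ if $p(\ell)=0$. The function $P$ is translation invariant, so it has only harmonics with $p(\ell)=0$.

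Put $f^\flat=\sum_{\ell\in\mathscr L}f_\ell$. Expanding $P_0$ and $q_0$ at $\xi'$ by Cauchy's inequalities, we obtain on $10\mathcal D'$

$$
\begin{aligned}
P&=\text{const}+\nabla P_0(\xi')\cdot I+P^\flat+O(\varepsilon^{1/2}h'^2),\\
q&=q_0(\xi')+q^\flat+O(\varepsilon^{1/4}h').
\end{aligned}\tag{11}
$$

*Step 3: the Hamiltonian.* Let $\chi=i\sum_{\mathscr L}P_\ell/\Delta_\ell$ and $\varphi=\varphi_\chi^1$. Then $\chi$ is real, $\{Z,\chi\}=-P^\flat$, and $\|\chi\|\preccurlyeq\varepsilon^{1/2-2\kappa}h'$. By Lemma 2(b), on $9\mathcal D'$,

$$
K\circ\varphi-K+P^\flat=(P\circ\varphi-P)-\int_0^1(P^\flat\circ\varphi^t_\chi-P^\flat)\,dt=O(\varepsilon^{1-4\kappa}h'^2).
$$

By (11), $K'=K\circ\varphi$ has the required form, with $\varpi'=\varpi+\nabla P_0(\xi')$. Also $K'-Z=\text{const}+O(\varepsilon^{1/2}h^2)$.

*Step 4: the speed.* Lemma 2(b) and (11) give

$$S\circ\varphi=c(I)+\tilde q,\qquad \tilde q=q_0(\xi')+q^\flat+O(\varepsilon^{1/4}h').$$

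Let $\gamma=i\sum_{\mathscr L}q_\ell/\Delta_\ell$. Then $\gamma$ is real, $\|\gamma\|\preccurlyeq\varepsilon^{1/4-\kappa}$, and $\{\gamma,Z\}+c\,\partial\gamma=q^\flat$. Operation (I) with $\varphi$, followed by (II) with $\gamma$, gives

$$S'-c(I)=\frac{\tilde q\circ\tau_\gamma-q^\flat-\{\gamma,K'-Z\}}{1+\partial\gamma}.$$

By Lemma 2, on $\mathcal D'$,

$$|\tilde q\circ\tau_\gamma-\tilde q|+|q_0(\xi')\partial\gamma|\preccurlyeq\varepsilon^{1/2-2\kappa}h',\qquad |\{\gamma,K'-Z\}|\preccurlyeq\varepsilon^{3/4-3\kappa}h'.$$

Thus $S'=c(I)+q_0(\xi')+O(\varepsilon^{1/4}h')$, and we put $c_0'=c_0+q_0(\xi')$. The other bounds in (10) follow from those on $\chi$ and $\gamma$, and from $|\nabla P_0(\xi')|+|q_0(\xi')|\preccurlyeq h$. ∎

**Proposition 4.** *All points of $\widehat{\mathfrak B}_0$, except a fraction $\lesssim N^{-2}$, have the form $\Phi(\zeta)$. Here $\zeta\in\widehat{\mathfrak B}$ for some box $\mathfrak B$ of level $n_*$, and $\Phi$ belongs to a normalized frame on $\mathcal D(\mathfrak B)$.*

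*Proof.* Let $\mathfrak B$ have level $n$. Let $\chi$ be real and translation invariant, with harmonics $|\ell|\le d$, and with $|\chi|\preccurlyeq\varepsilon^{2/5}h_n$ on $10\mathcal D(\mathfrak B)$. We claim that $\varphi^1_\chi$ maps all but a fraction $N^{-2}$ of $\widehat{\mathfrak B}$ into $\widehat{\mathfrak B}$.

If $\ell_k\ne0$ and $p(\ell)=0$, the support of $\ell$ contains some $k'\ne k$ with $|k'|\ge|k|/d$. On $\widehat{\mathfrak B}$ we have $|z_j|^2\le A_j$ for all $j$. So Lemma 2(a) and (9) give

$$|\chi_\ell|\preccurlyeq\varepsilon^{2/5}\min\big(h_n,\sqrt{A_kA_{k'}}\big)\preccurlyeq\varepsilon^{2/5}s_{n,k}.$$

Hence $|\{I_k,\chi\}|\le\sum_\ell|\ell_k||\chi_\ell|\le N^{-4}s_{n,k}$ on $\widehat{\mathfrak B}$. A trajectory can therefore leave in unit time only if some $I_k$ starts within $N^{-4}s_{n,k}$ of an endpoint. This proves the claim. It applies to the generators of Lemma 3, and to $\chi_3,\chi_4$ at level $0$.

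Apply Lemma 3 inductively to all retained boxes. Set $\mathcal G(\mathfrak B)=\widehat{\mathfrak B}$ at level $n_*$. At lower levels set

$$\mathcal G(\mathfrak B)=\bigcup_{\mathfrak B'\text{ retained}}\widehat{\mathfrak B'}\cap\varphi_{\mathfrak B'}\big(\mathcal G(\mathfrak B')\big),$$

where $\varphi_{\mathfrak B'}$ is the flow given by Lemma 3. These flows preserve volume, and distinct boxes overlap in null sets. So the largest relative volume of $\widehat{\mathfrak B}\setminus\mathcal G(\mathfrak B)$ increases by at most $2N^{-2}$ per level. The set $\widehat{\mathfrak B}_0\cap\Phi_0(\mathcal G(\mathfrak B_0))$ has the required properties. ∎

## 5. An approximate solution

**Proposition 5.** *With probability at least $1-\varepsilon^\delta$, there is a real trajectory $u^a(t)$ of $H^\sharp$, $|t|\le T$, with the following properties.*

*(i) $\|u_0-u^a(0)\|_{m+6}\le\varepsilon^R$.*

*(ii) $|\tau_yu^a(t)|\le\varepsilon^{9/10}$ for $|\operatorname{Im}y|\le1/N_0$. For $j\le\nu_1$, $\|\partial_t^ju^a\|_{\nu_1}\lesssim\varepsilon^{4/5}$. The defect $f^a=u^a_t-F(u^a)$ is $O(\varepsilon^\infty)$ in every Sobolev norm.*

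*(iii) The propagator of the linearization of $F_{H^\sharp}$ along $u^a$, between any two times, has entries between modes $j$ and $k$ bounded by $\varepsilon^{-7r}e^{-||j|-|k||/N_0}$.*

*(iv) With $V^a=V(u^a)$, there is a smooth real function $J(t,x)$ such that*

$$\|J-1\|_{C^3_x}\le\tfrac12,\qquad(\partial_t+V^a\partial_x)J=(V^a_x+e)J,\qquad\|e\|_{C^1_x}\le\varepsilon^{3r}.$$

*(v) $|I(u^a(t))-I(u^a(0))|\preccurlyeq\varepsilon^{2.44}$. Also $|u^a-u^{qp}|\lesssim\varepsilon^{3r/2}$ for an $E$-valued quasi-periodic function $u^{qp}$ with at most $2N_0$ frequencies.*

*Proof.* **The data.** A standard complex Gaussian has the law of $\sqrt Y$ times an independent uniform point of the unit disc, where $Y$ has density $ye^{-y}$. Represent each $g_k$ in this way. Outside an event of probability $\lesssim N^{-3}$, we have $N^{-2}\le Y_k\le N$ for all $|k|\le N$.

Conditionally on the $Y_k$, the point $\Pi_Nu_0$ is uniform in $\widehat{\mathfrak B}_0$. Use Proposition 4 for this point, and Chebyshev's inequality with $s_0$ large for the tail. With probability at least $1-N^{-1}$,

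$$\Pi_Nu_0=\Phi(\zeta^0),\qquad\zeta^0\in\widehat{\mathfrak B},\qquad\|(1-\Pi_N)u_0\|_{m+6}\le\varepsilon^{R+1},$$

for a normalized frame of level $n_*$. Write $\mathcal D=\mathcal D(\mathfrak B)$ and $h=h_{n_*}=\varepsilon^{3r+2-\kappa}$.

For $s_0$ large and $|k|>N_0$, we have $A_k\le\varepsilon^{2R+8r}$. The corresponding side of $\mathfrak B$ is then all of $[0,A_k]$. So $\zeta^1=\Pi_{N_0}\zeta^0$ lies in $\widehat{\mathfrak B}$, and $|\zeta^1-\zeta^0|\le\varepsilon^{R+4r}$.

A translation with $|\operatorname{Im}y|\le1/N_0$ preserves the actions of $\zeta^1$ and changes its coordinates by bounded factors. Therefore

$$
\text{the polydisc of radius $h$ about $\tau_y\zeta^1$ lies in $\tfrac12\mathcal D$, for $|\operatorname{Im}y|\le1/N_0$.}\tag{12}
$$

**The flow.** Write $K=\text{const}+\Omega\cdot I+\tilde K$, where $\Omega=\nabla Z(\xi)$ is real and $\tilde K=Z_4(I-\xi)+P$. Then $\|\tilde K\|\preccurlyeq h^2$.

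In real time, the flow of $\Omega\cdot I$ preserves $I_k$, $|z_k|$ and $|\bar z_k|$. Let $\theta\in\mathbb C$ with $|\theta|\le\varepsilon^{-3r/2}$, so that $|\theta|hT\le\varepsilon^{r/2}$. By the first estimate of Lemma 2(b), the flow of $\Omega\cdot I+\theta\tilde K$ maps $\frac12\mathcal D$ into $\frac34\mathcal D$ for $|t|\le T$.

Thus $\Psi_t=\Phi\circ\varphi_K^t$ is holomorphic and symplectic on $\frac12\mathcal D$, commutes with translations, and is bounded by $\varepsilon^{9/10}$. Define $u^a(t)=\Psi_t(\zeta^1)$.

**(i)** By (12) and Cauchy's inequality, $|\Phi(\zeta^0)-\Phi(\zeta^1)|\preccurlyeq h^{-1}\varepsilon^{R+4r}\le\varepsilon^{R+3}$. Add the tail.

**(ii)** Analytic continuation in $y$ gives $\tau_yu^a=\Psi_t(\tau_y\zeta^1)$, and hence the first bound. So the $k$-th coordinates of $u^a$ are at most $\varepsilon^{9/10}e^{-|k|/N_0}$. Applying (F1) to $\tau_yu^a$ shows that the Fourier coefficients of $F(u^a)$ are $\lesssim e^{-|k|/N_0}$.

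Since $N/N_0\gtrsim\varepsilon^{-\delta/2}$, the structure of $Q$ gives

$$f^a=F_Q(u^a)-(1-\Pi_N)F(u^a)=O(\varepsilon^\infty).$$

The ordinary differential equation extends each $\tau_yu^a$ to complex times within $N^{-C}$ of $[-T,T]$, with the bound $2\varepsilon^{9/10}$. So the time derivatives of $f^a$ are also $O(\varepsilon^\infty)$.

For $\delta_0$ small, the exponential decay gives $\|u^a\|_{2\nu_1+4}\lesssim\varepsilon^{4/5}$. Differentiating $u^a_t=F(u^a)+f^a$ and using (F1) bounds the time derivatives of $u^a$.

**(iii)** The matrix $U(t)=d\Psi_t(\zeta^1)$ is a fundamental matrix of the linearized system. By (12), the entries of $\tau_yU(t)\tau_{-y}=d\Psi_t(\tau_y\zeta^1)$ are at most $h^{-1}$. Hence the entries of $U(t)$ are at most $h^{-1}e^{-||j|-|k||/N_0}$.

Since $U(t)$ is symplectic, its inverse obeys the same bound. Multiplying $U(t)$ by $U(t')^{-1}$ gives (iii), because $4Nh^{-2}\le\varepsilon^{-7r}$.

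**(iv)** Take $\zeta(t)=\varphi_K^t(\zeta^1)$ in (6), and put $q(t,y)=q(\tau_y\zeta(t))$. Lemma 2(c) gives $\|X-y\|_{C^4_y}\preccurlyeq\varepsilon^{1/5}$ and $\|q\|_{C^2_y}\preccurlyeq h$. The term $c(I)$ does not depend on $y$. So differentiating (6) gives

$$(\partial_t+S\partial_y)X_y=\big(V^a_x(t,X)-q_y\big)X_y .$$

Define $J(t,X)=X_y$ and $e(t,X)=-q_y$.

**(v)** The first claim follows from (10) and $\zeta(t)\in\mathcal D$. The function $\theta\mapsto\Phi(\varphi^t_{\Omega\cdot I+\theta\tilde K}(\zeta^1))$ is holomorphic and bounded by $1$ for $|\theta|<\varepsilon^{-3r/2}$. Its values at $\theta=1$ and $\theta=0$ therefore differ by $\lesssim\varepsilon^{3r/2}$. The value at $\theta=0$ is the required $u^{qp}$. ∎

## 6. An energy estimate with smoothing error

Put $|(\alpha,\beta)|_{\mathcal E}=\|\alpha\|_{-1/4}+\|\beta\|_{1/4}$.

**Lemma 6.** *For every $\rho\ge1$ there are $\nu,c,C>0$ with the following property. Let $V,a$ be real functions on $[0,T']\times\mathbb T$ with $\|V\|_{C^\nu_{t,x}}+\|a-1\|_{C^\nu_{t,x}}\le c$. Let $(\alpha,\beta)\in C^1_tH^2_x$ be a real solution of*

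$$\alpha_t+(V\alpha)_x-|D|\beta=f_1,\qquad\beta_t+V\beta_x+a\alpha=f_2. \tag{13}$$

*Then, with $C$ independent of $T'$,*

$$|(\alpha,\beta)(t)|_{\mathcal E}\le C|(\alpha,\beta)(0)|_{\mathcal E}+C\int_0^t\big(\|(\alpha,\beta)\|_{-\rho}+|(f_1,f_2)|_{\mathcal E}\big)\,dt'.$$

*Proof.* By approximation, putting the errors into $f$, we may assume that $V$ and $a$ are smooth. The construction below is finite and uses bounds on only finitely many of their derivatives. We may also replace $|D|$ by $\Lambda=|D|+\Pi_0$, since the difference is smoothing.

Let $\mathcal T=V\partial_x$. Denote by $\top$ the transpose for the bilinear form $\int fg$, so that $\mathcal T^\top=-\mathcal T-V_x$. For a time-dependent operator $M$, put

$$\mathcal R(M)=M_t+\mathcal TM+M\mathcal T^\top+M\Lambda M+a.$$

If $M=M^\top$, then $\mathcal R(M)=\mathcal R(M)^\top$. We construct a symmetric $M$ for which $\mathcal R(M)$ is smoothing.

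Start with $M^{(0)}=ia^{1/4}\Lambda^{-1/2}a^{1/4}$. For any pseudodifferential operator $A$, the operator $\mathcal TA+A\mathcal T^\top=[\mathcal T,A]-AV_x$ has the same order as $A$. Hence $\mathcal R(M^{(0)})$ has order $-\frac12$.

Suppose that $\mathcal R_n=\mathcal R(M^{(n)})$ has order $-\frac{n+1}2$ and that $M^{(n)}-M^{(0)}$ has order $-1$. Set

$$M^{(n+1)}=M^{(n)}+A,\qquad A=\tfrac i2\,a^{-1/4}\Lambda^{-1/4}\,\mathcal R_n\,\Lambda^{-1/4}a^{-1/4}.$$

Then $A$ is symmetric of order $-\frac{n+2}2$. By symbolic calculus, $\mathcal R_n+M^{(0)}\Lambda A+A\Lambda M^{(0)}$ has order $-\frac{n+3}2$. Every other term of $\mathcal R(M^{(n+1)})$ has order at most $-\frac{n+2}2$. After finitely many steps we obtain $M$ such that $\mathcal R=\mathcal R(M)$ has order $-\rho-1$.

Write $M=M_1+iM_2$, with $M_1,M_2$ real symmetric operators. When $V=0$ and $a=1$, the construction gives $M=i\Lambda^{-1/2}$. In general, $M-i\Lambda^{-1/2}$ has order $-\frac12$ and norm $O(c)$ on any fixed range of Sobolev spaces. So for small $c$, $M_2$ is positive, and it is an isomorphism $H^{s-1/2}\to H^s$ for $|s|\le\rho+2$.

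Put $W=\beta-M\alpha$. With the Hermitian product,

$$\mathscr E:=\langle M_2^{-1}W,W\rangle=\langle M_2^{-1}(\beta-M_1\alpha),\beta-M_1\alpha\rangle+\langle M_2\alpha,\alpha\rangle\simeq|(\alpha,\beta)|_{\mathcal E}^2 .$$

Let $\mathcal A=\mathcal T+M\Lambda$. Direct computation gives

$$W_t=-\mathcal AW-\mathcal R\alpha+f_2-Mf_1,\qquad\partial_tM_2+\mathcal AM_2+M_2\mathcal A^*=\operatorname{Im}\mathcal R .$$

With $\tilde W=M_2^{-1}W$, it follows that

$$\frac{d\mathscr E}{dt}=-\langle(\operatorname{Im}\mathcal R)\tilde W,\tilde W\rangle+2\operatorname{Re}\langle f_2-Mf_1-\mathcal R\alpha,\tilde W\rangle .$$

The right side is $\lesssim\mathscr E^{1/2}\big(\|(\alpha,\beta)\|_{-\rho}+|(f_1,f_2)|_{\mathcal E}\big)$. Integrate in time. ∎

## 7. Proof of the Theorem

Work on the event of Proposition 5. By (F1) and (F4), there is a local solution $u$, continuous in $H^{m+5}$. It continues as long as $\|u\|_7$ stays small. We treat $t\ge0$; negative times are identical.

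Let $v=(v_1,v_2)=u-u^a$ and $B^a=B(u^a)$. The coefficients $V,B,a$ refer to $u$. Define

$$\alpha=\partial_x^mv_1,\qquad\beta=\partial_x^mv_2-B\,\partial_x^mv_1-mB_x\,\partial_x^{m-1}v_1,$$
$$\mathcal N_0=|(v_1,v_2-B^av_1)|_{\mathcal E},\qquad\mathcal N_m=|(\alpha,\beta)|_{\mathcal E}.$$

At $t=0$, both norms are $\lesssim\varepsilon^R$. Assume that on $[0,T']$, with $T'\le T$,

$$\mathcal N_0\le\varepsilon^{R/2},\qquad\mathcal N_m+\|v\|_{m-1/4}\le\varepsilon. \tag{14}$$

We shall improve both bounds. Since $\|v\|_{-1/4}\lesssim\mathcal N_0$, interpolation gives

$$\|v\|_{7/2}\lesssim\varepsilon^{3R/8},\qquad\|v\|_{m-1/2}\le\mu:=\varepsilon^{12r}. \tag{15}$$

### Step 1: the low modes

By (F1), (15) and Proposition 5(ii),

$$v_t=dF(u^a)v+f,\qquad\|f\|_1\lesssim\varepsilon^{3R/4}. \tag{16}$$

Projecting gives

$$\partial_t\Pi_Nv=dF_{H^\sharp}(u^a)\Pi_Nv+g+\Pi_Nf,$$
$$g=\Pi_NdF(u^a)(1-\Pi_N)v-dF_Q(u^a)\Pi_Nv .$$

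Apply (F1) at the complex translates of $u^a$. This shows that the Fourier matrix entries of $dF(u^a)$ are $\lesssim|k|^4e^{-|j-k|/N_0}$, where $k$ is the input frequency.

Each monomial of $Q$ has two factors with index of modulus above $N/2$. So every term of $\Pi_{N/2}dF_Q(u^a)$ retains a coordinate of $u^a$ with such an index. Consequently

$$|g|\preccurlyeq1,\qquad|\Pi_{N/2}g|=O(\varepsilon^\infty).$$

By Proposition 5(iii), the modes of $g$ above $N/2$ affect the modes below $N/4$ only by $O(\varepsilon^\infty)$. Duhamel's formula gives

$$\|\Pi_{N/4}v\|_0\preccurlyeq\varepsilon^{-7r}\big(\varepsilon^R+T\varepsilon^{3R/4}\big).$$

Since $N^{1-\rho}\le\varepsilon^{r+1}$, we conclude that

$$\|v\|_{-\rho}\lesssim\varepsilon^{3R/4-9r}+N^{1-\rho}\mathcal N_0\lesssim\varepsilon^{R/2+r+1}. \tag{17}$$

### Step 2: the low norm

By (16) and (4), the pair $(v_1,v_2-B^av_1)$ solves (13) with the coefficients of $u^a$. The forcing comes from $f$, from the smoothing operator in (F2), and from the mean removed from (3). For $\nu_1$ large, its $\mathcal E$-norm is $\lesssim\|f\|_1+\|v\|_{-\rho}$, and the coefficients satisfy the hypothesis of Lemma 6. By (17),

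$$\mathcal N_0\lesssim\varepsilon^R+T\varepsilon^{R/2+r+1}\lesssim\varepsilon^{R/2+1}. \tag{18}$$

### Step 3: the differentiated equation

We have $\|u\|_{m-1/2}\lesssim\varepsilon^{4/5}$. By (1) and (F1), the functions $V$, $B$ and $a-1$ are $\lesssim\varepsilon^{4/5}$ in $C^\nu_{t,x}$ for any absolute constant $\nu$, provided $m_0$ is large. Steps 3 and 4 use only an absolute number of their derivatives.

Write $\equiv$ for equality up to terms that are $\lesssim\mu$ in $H^{1/2}$. By (15), an operator of order $-1$ applied to $\partial_x^mv$ gives such a term.

Let $L_j(u)=\frac{d^j}{dy^j}L(\tau_yu)|_{y=0}$. This is the $j$-fold commutator of $\partial_x$ with $L(u)$. By (F2), up to smoothing operators it is obtained by replacing $G(\eta)$ with $|D|$ in (3) and differentiating the coefficients.

Since $\partial_x^m$ kills constants, we may disregard the removal of means. Apply Faà di Bruno's formula to $\partial_x^mF(u)=\frac{d^m}{dy^m}F(\tau_yu)|_{y=0}$. It gives

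$$\partial_x^mF(u)=\sum_{j=0}^4\binom mjL_j(u)\,\partial_x^{m-j}u+\mathcal S(u).$$

Here $\mathcal S$ is a sum of differentials of $F$ applied to derivatives of $u$ of order at most $m-5$. By (F1) with $\nu=\frac72$,

$$\|\mathcal S(u)-\mathcal S(u^a)\|_{5/2}+\sum_{j\le4}\big\|(L_j(u)-L_j(u^a))\partial_x^{m-j}u^a\big\|_{5/2}\lesssim\|v\|_{m-1}\le\mu .$$

Each $L_j$ has order $1$, so $L_j(u)\partial_x^{m-j}v\equiv0$ for $j\ge2$. Thus

$$\partial_t\partial_x^mv\equiv L(u)\partial_x^mv+mL_1(u)\partial_x^{m-1}v .$$

Put $\phi=\partial_x^mv_2$ and $\beta_0=\phi-B\alpha$. From (3) and $|D|\partial_x^{-1}=\mathcal H$,

$$L_1(u)\partial_x^{m-1}v\equiv\binom{-V_x\alpha-B_x\mathcal H\alpha}{-V_x\phi+B_x\mathcal H\beta_0-BB_x\mathcal H\alpha}.$$

Identity (4) now gives

$$
\begin{aligned}
\alpha_t+(V\alpha)_x-|D|\beta_0&\equiv-mV_x\alpha-mB_x\mathcal H\alpha,\\
(\partial_t+V\partial_x)\beta_0+a\alpha&\equiv-mV_x\beta_0+mB_x\mathcal H\beta_0 .
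\end{aligned}
$$

The first line implies $(\partial_t+V\partial_x)\partial_x^{-1}\alpha\equiv\mathcal H\beta_0$. Since $\beta=\beta_0-mB_x\partial_x^{-1}\alpha$, passing from $\beta_0$ to $\beta$ cancels both terms containing $\mathcal H$:

$$
\alpha_t+(V\alpha)_x-|D|\beta\equiv-mV_x\alpha,\qquad\beta_t+V\beta_x+a\alpha\equiv-mV_x\beta. \tag{19}
$$

### Step 4: the high norm

The terms $mV_x$ in (19) could cause exponential growth. The weight $J$ removes them. By Proposition 5(iv) and (15),

$$(\partial_t+V\partial_x)J=(V_x+e')J,\qquad\|e'\|_{C^1_x}\lesssim\varepsilon^{3r}.$$

Hence $J^m(\alpha,\beta)$ solves (13) with forcing

$$(f_1,f_2)\equiv m\,e'J^m(\alpha,\beta)+\big([J^m,|D|]\beta,\ 0\big).$$

The commutator has order $0$, and

$$\|\beta\|_{-1/4}\le\|\beta\|_{-1/2}^{2/3}\|\beta\|_{1/4}^{1/3}\lesssim\mu^{2/3}.$$

So $|(f_1,f_2)|_{\mathcal E}\lesssim\varepsilon^{3r}$. Also $\|J^m(\alpha,\beta)\|_{-1}\lesssim\mu$. Lemma 6, applied with $1$ in place of $\rho$, gives

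$$\mathcal N_m\lesssim\varepsilon^R+T\varepsilon^{3r}\lesssim\varepsilon^{2r},\qquad\|v\|_{m-1/4}\lesssim\mathcal N_m+\mu\lesssim\varepsilon^{2r}. \tag{20}$$

### Conclusion

For small $\varepsilon$, (18) and (20) strictly improve (14). By continuity and (F4), the solution exists on $[-T,T]$, and there

$$\|u-u^a\|_{m-1/2}\le\varepsilon^{12r}.$$

This proves statement 1. Statements 2 and 3 follow from this bound and Proposition 5(v). Indeed $u^a$ and $u^{qp}$ have frequencies at most $N$, so passing to the weighted norms costs only a factor $\preccurlyeq1$, and $2.44>12/5$. ∎
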